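\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times,hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Fam}{\mathcal{F}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\bias}{bias}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{Beyond the Johnson Barrier:\\ The Subspace versus Point Test up to the Distance of the Code}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the subspace versus point test, a function $f\colon\F_q^n\to\F_q$ comes with a table that lists a polynomial of degree at most $d$ for each $k$-dimensional affine subspace, and the verifier compares a random entry with $f$ at a random point. From acceptance probability $\eps$, one would like to conclude that $f$ agrees with a global degree $d$ polynomial on about an $\eps$ fraction of the points. When $d$ is proportional to $q$, existing analyses need $\eps$ to exceed the Johnson bound $\sqrt{d/q}$.

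We prove that over large prime fields $\eps\geq d/q+\delta$ suffices, for every fixed $\delta>0$ and a constant $k=k(\delta)$. The main step shows that at most $q^{O_\delta(1)}$ polynomials have agreement $d/q+\delta$ with $f$, regardless of $n$ and $d$. This also gives a $\poly(q,n)$ time local list decoder for these Reed--Muller codes up to their minimum distance.
\end{abstract}

\section{Introduction}
\subsection{Low degree testing and list decoding}
Reed--Muller codes owe much of their place in complexity theory to two local properties. They can be tested locally, which underlies the PCP theorem~\cite{RSu,ALMSS}, and they can be list decoded locally, which underlies hardness amplification~\cite{STV}. In both uses one wants to recover a polynomial $g\colon\F_q^n\to\F_q$ of total degree at most $d$ from a function $f$ that agrees with it on as few points as possible.

Call a $k$-dimensional affine subspace a \emph{$k$-flat}. In the $k$-flat versus point test, the verifier has access to $f$ and to a table $T$ that gives a polynomial $T(V)$ of degree at most $d$ on each $k$-flat $V$. The test is:
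\begin{enumerate}
\item Sample a uniformly random $k$-flat $V\subseteq\F_q^n$.
\item Sample a uniformly random point $x\in V$.
\item Accept if $T(V)(x)=f(x)$.
\end{enumerate}
A degree $d$ polynomial and its restrictions are always accepted. The soundness question asks how small the acceptance probability can be while still forcing $f$ to resemble such a polynomial.

The first results for small acceptance probability are due to Raz and Safra~\cite{RS} for planes and to Arora and Sudan~\cite{AS} for lines. Later work reduced the threshold for planes~\cite{MR} and for lines~\cite{HKSS}, most recently in work of Kominers, Thaler and Zheng (see~\cite{HKKSS} for a current account). For cubes, Bhangale, Dinur and Livni Navon~\cite{BDN} and Minzer and Zheng~\cite{MZ} analyzed the test that compares two entries of the table, and the latter reached soundness $\poly(d)/q$. By Cauchy--Schwarz, this gives $\poly(d)/\sqrt q$ for the cube versus point test.

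To our knowledge, none of these analyses goes below $\sqrt{d/q}$, and there is a reason. Two polynomials that each have agreement $\eps$ with $f$ need only have agreement about $\eps^2$ with each other, and distinct polynomials may have agreement $d/q$. This is the Johnson bound. The known local list decoders for degree proportional to $q$ stop at the same place; see~\cite{STV} and the survey~\cite{KR}. The distance of the code, however, suggests that the right threshold is $d/q$.

For list sizes, the threshold $d/q$ is known in two special regimes. The first is fixed degree. Gopalan, Klivans and Zuckerman~\cite{GKZ} conjectured that lists stay bounded up to the minimum distance over a fixed field. Bhowmick and Lovett proved this for prime fields~\cite{BL1}, and obtained lists of size $q^{c(d)}$ when the prime $q$ grows~\cite{BL2}. The second is one variable. Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} (see also~\cite{Jer,HKS}) recently showed that Reed--Solomon codes over prime fields are list decodable up to capacity.

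Local algorithms need more than this, since in their applications $d$ and $n$ both grow while the list must stay polynomial in $q$. We show that in this regime, too, testing and local decoding work down to agreement $d/q+\delta$. Write $\agr(g,f)$ for the fraction of points in the domain of $g$ on which $g=f$.

\begin{theorem}\label{th:main}
For every $\delta\in(0,1)$ there are $k_0,q_0$ such that the following holds. Let $q\geq q_0$ be prime, $d\leq(1-\delta)q$, $n\geq k\geq k_0$, $f\colon\F_q^n\to\F_q$ and $\eps\geq d/q+\delta$.
\begin{enumerate}
\item Outside a set of less than a $1/q$ fraction of the $k$-flats $V$, every polynomial $h$ on $V$ of degree at most $d$ with $\agr(h,f)\geq\eps$ is the restriction of a polynomial $g$ on $\F_q^n$ of degree at most $d$ with $\agr(g,f)\geq\eps-1/q$.
\item If $f$ and some table pass the $k$-flat versus point test with probability $\eps$, then some polynomial $g$ on $\F_q^n$ of degree at most $d$ has $\agr(g,f)\geq\eps-2/q$.
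\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:list}
For every $\delta\in(0,1)$ there are $C,q_0$ such that the following holds for all primes $q\geq q_0$, all $d\leq(1-\delta)q$, all $n$ and all $f\colon\F_q^n\to\F_q$.
\begin{enumerate}
\item At most $q^C$ polynomials $g$ of degree at most $d$ have $\agr(g,f)\geq d/q+\delta$.
\item A randomized algorithm with oracle access to $f$ outputs at most $q^C$ randomized oracle programs. With probability at least $1-1/q$, for each such $g$ one of the programs outputs $g(y)$ on every input $y$ with probability at least $1-1/q$. The algorithm and the programs run in time $q^C\poly(n)$.
\end{enumerate}
\end{theorem}

Together these give soundness in the list decoding form used in PCPs. For every $f$ there is a list of $q^{O_\delta(1)}$ global polynomials such that, for every $k\geq k_0$ and every table,
\begin{equation}\label{eq:pcp}
\Pr[\text{the test accepts and $T(V)$ is not the restriction of a list member}]\leq \frac dq+\delta+\frac1q .
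\end{equation}
Indeed, take all polynomials with agreement at least $d/q+\delta/2$, and apply item 1 of Theorem~\ref{th:main} to the entries with agreement at least $d/q+\delta$.

The term $d/q$ cannot be lowered in Theorem~\ref{th:list}, nor in~\eqref{eq:pcp} with a list size that is independent of $k$. Let $f=0$, $d\geq1$, and consider
\begin{equation}\label{eq:example}
P_\ell=\ell(\ell-1)\cdots(\ell-d+1),\qquad \ell\text{ a nonconstant affine function}.
\end{equation}
Each $P_\ell$ has agreement exactly $d/q$ with $f$, and a $k$-flat carries at least $q^{k-1}$ distinct polynomials of this form. So for any shorter list, some table passes with probability $d/q$ although none of its entries comes from the list.

The results have limits. The constants $k_0$ and $C$ come from a regularization argument and are very large, so we obtain nothing new for lines, planes or cubes. We treat prime fields only, and $\delta$ is a constant, so the gain over the Johnson bound is for $d=\Omega(q)$. We also do not claim that $d/q$ is optimal for item 2 of Theorem~\ref{th:main} on its own.

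\subsection{Proof Overview}
The proof adapts the conditioning argument of Minzer and Zheng~\cite{MZ}, which builds on~\cite{BDN} and on the work of Impagliazzo, Kabanets and Wigderson~\cite{IKW}.

\paragraph{High level description.}
That argument pins a point and partitions the cubes through it by the value they assign to the point. A part that is heavy compared to the sampling error defines a global function, which the Rubinfeld--Sudan theorem turns into a polynomial. Collision probabilities for the values at two pinned points then relate different parts.

Below the Johnson bound, one pinned value no longer identifies a polynomial. We therefore pin a $t$-flat $A$, and partition the $k$-flats through $A$ by the polynomial that the table assigns to $A$. Suppose that lists have size at most $q^C$ in every dimension. Then there are at most $q^C$ parts, and for $t\gg C$ the pinned polynomial determines the value at almost any further point, as in the decoders of~\cite{STV,GKZ}. For $k\gg t$ the largest part is heavy enough, and the argument goes through.

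The difficulty is to get an exponent $C$ that does not grow with the dimension. A bound for lines is not enough by itself: the family~\eqref{eq:example} has only $q^2$ restrictions to a line, but at least $q^{t-1}$ restrictions to a $t$-flat. We show that every very large list contains a family that behaves like~\eqref{eq:example}, and that such a family cannot have agreement noticeably above $d/q$. To do so we run the conditioning argument a second time, now on the list itself.

\paragraph{A more detailed description.}
We begin with a polynomial bound in each fixed dimension. The interpolation of~\cite{BCPZZ} gives a differential equation for the list on a plane, viewed as the line $\F_{q^2}$. The degree there exceeds the characteristic, so one equation leaves many coefficients undetermined. Using the conjugate equation as well, we determine all but a constant number of them.

Next we show that within a family of polynomial size, a member is typically identified by boundedly many derivatives along a random hyperplane. Otherwise, a walk that moves between members with high order contact would reach too many members. Derivatives of bounded order are polynomials of bounded degree in the direction. So for half of the members $P$ of the global list we get
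\[
P(y)=\Phi\bigl(y,\xi^P(y)\bigr)\qquad\text{for almost all }y,
\]
where $\Phi$ is one fixed function and $\xi^P$ is a bounded tuple of polynomials of bounded degree. In~\eqref{eq:example}, $\xi^P$ is $\ell$.

Now compare $\xi^P$ and $\xi^{P'}$ on a random line, for two random members $P,P'$. If they collide noticeably more often than uniform tuples would, the bias versus rank theorem lets us condition on a heavy part of the family and simplify $\xi$. This regularization, in the style of Green and Tao~\cite{GT}, ends after boundedly many steps. At that point the graphs of the maps $\xi^P$ are equidistributed along lines. After a shift, $\Phi$ then passes the Rubinfeld--Sudan test in the variables $(y,v)$ jointly, so it is close to a polynomial $F(y,v)$ of degree $d$. If $F$ depends on $v$, its agreement with $f(y)$ is at most $d/q$. Hence it does not, and the remaining family is a single polynomial.

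\section{Preliminaries}
\subsection{Notations}
Fix $\delta\in(0,1)$. Throughout, $q$ is a prime that is sufficiently large in terms of $\delta$ and of the constants we introduce. We write $\F=\F_q$ and $\rho=d/q$, and assume $\rho\leq1-\delta$. The function $f\colon\F^n\to\F$ is fixed. For a flat $U$, let $\Po(U)$ be the space of polynomials on $U$ of total degree at most $d$, and let
\[
\Li_\gamma(U)=\{h\in\Po(U)\;:\;\agr(h,f)\geq\rho+\gamma\}.
\]
By the Schwartz--Zippel lemma, distinct members of $\Po(U)$ differ on at least a $\delta$ fraction of $U$. Two functions are \emph{$\eta$-close} if they differ on at most an $\eta$ fraction of the inputs. For a flat $A$ and a point $y\notin A$, we write $A_y$ for the smallest flat containing both. Finally, $\omega=\exp(2\pi i/q)$.

\subsection{Sampling by Flats}
\begin{lemma}\label{lm:sample}
Let $U$ be a uniformly random $t$-flat inside a flat $V$.
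\begin{enumerate}
\item If $h\in\Li_\delta(V)$, then $\Pr[h|_U\notin\Li_{\delta/2}(U)]\leq\delta^{-2}q^{-t}$.
\item If $h,h'\in\Po(V)$ are distinct, then $\Pr[h|_U=h'|_U]\leq\delta^{-1}q^{-t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two distinct random points of $U$ form a uniform pair of distinct points of $V$. So if a set has density $\mu$ in $V$, its density in $U$ has mean $\mu$ and variance at most $\mu(1-\mu)q^{-t}$. Apply Chebyshev's inequality to $\{h=f\}$ and to $\{h\neq h'\}$.
\end{proof}

\begin{lemma}\label{lm:link}
Let $A\subseteq\F^n$ be a $t$-flat, let $t+4\leq k\leq n$, and let $\C$ consist of a $\mu>0$ fraction of the $k$-flats containing $A$. For every $E\subseteq\F^n\times\F^n$,
\[
\Bigl|\Pr_{V\in\C,\;y,y'\in V}[(y,y')\in E]-\Pr_{y,y'\in\F^n}[(y,y')\in E]\Bigr|\leq\sqrt{6q^{t+3-k}/\mu}.
\]
\end{lemma}
\begin{proof}
Take a uniform $k$-flat $V\supseteq A$ and four independent points in it. Except with probability $\gamma=2q^{t+3-k}$, they span a $(t+4)$-flat together with $A$. Conditioned on this, they are uniform among such quadruples, by symmetry. The same is true for four uniform points of $\F^n$, so the two distributions are within statistical distance $\gamma$.

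Let $p$ be the density of $E$, and let $X_V$ be its density in $V\times V$. Then $\E X_V\geq p-\gamma$ and $\E X_V^2\leq p^2+\gamma$, so $\E(X_V-p)^2\leq3\gamma$. Conditioning on $V\in\C$ increases this by a factor of at most $1/\mu$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Facts about Polynomials}
We use the Rubinfeld--Sudan theorem. The characterization of degree by lines in the stated range of $d$ can be found in~\cite{FS}.

\begin{theorem}[\cite{RSu,FS}]\label{th:RS}
Let $q$ be prime, $d\leq q-2$ and $G\colon\F^m\to\F$. Suppose that for uniform $y,z\in\F^m$, the map $\lambda\mapsto G(y+\lambda z)$ fails to be a polynomial of degree at most $d$ with probability at most $\eta\leq\frac{1}{2(d+2)^2}$. Then $G$ is $2\eta$-close to a polynomial of degree at most $d$.
\end{theorem}
In particular, the theorem applies when $\eta\leq q^{-3}$. The next variant of the Schwartz--Zippel lemma is from the work of Bhowmick and Lovett~\cite{BL1,BL2}.

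\begin{lemma}\label{lm:SZ}
If $F\in\Po(\F^n\times\F^s)$ depends on its last $s$ variables, then $\Pr_{y,v}[F(y,v)=f(y)]\leq\rho$.
\end{lemma}
\begin{proof}
Let $e\geq1$ be the degree of $F$ in $v$. Some monomial of degree $e$ in $v$ has a nonzero coefficient, which is a polynomial in $y$ of degree at most $d-e$. This coefficient vanishes with probability at most $(d-e)/q$. When it does not vanish, $F(y,\cdot)-f(y)$ is a nonzero polynomial of degree $e$, and is zero with probability at most $e/q$.
\end{proof}

Let $D_hg(y)=g(y+h)-g(y)$. If $g$ has degree at most $e$, where $1\leq e<q$, then $\tilde g(h_1,\dots,h_e)=D_{h_1}\cdots D_{h_e}g$ is a symmetric $e$-linear form, and $\tilde g(y,\dots,y)/e!$ is the degree $e$ part of $g$. Put $\bias_e(g)=\E_{h_1,\dots,h_e}\omega^{\tilde g(h_1,\dots,h_e)}$, which lies in $[0,1]$.

\begin{theorem}[\cite{Mil}; see also~\cite{BL2,Jan}]\label{th:rank}
For all $e\geq2$ and $K$ there is $R=R(e,K)$, independent of $q$ and $n$, with the following property. Every $e$-linear form $\alpha$ on $\F^n$ with $\E\omega^{\alpha}\geq q^{-K}$ is a sum of at most $R$ terms, each a product of two multilinear forms in complementary nonempty sets of the arguments.
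\end{theorem}
Restricting to the diagonal, $\bias_e(g)\geq q^{-K}$ implies that
\begin{equation}\label{eq:rank}
g=g_0+\sum_{j=1}^Rg_jg_j'\qquad\text{with all }g_j,g_j'\text{ of degree at most }e-1.
\end{equation}
This also holds for $e=1$ with $R=0$, since a nonzero linear form has bias $0$.

\section{The Main Argument}
\subsection{Lists in Constant Dimension}\label{sec:const}
In this section we bound the list on a $t$-flat by a power of $q$ whose exponent may depend on $t$. Let $\K=\F_{q^2}$. The Hasse derivatives of $u\in\K[X]$ are defined by $u(X+Z)=\sum_ju^{[j]}(X)Z^j$. For $Q\in\K[X,Y_0,\dots,Y_r]$ we write $Q[u]=Q(X,u,u^{[1]},\dots,u^{[r]})$.

The first lemma is the interpolation step of~\cite{BCPZZ}; see also~\cite{Jer,HKS}. We include the proof because we use it for degrees larger than the characteristic.

\begin{lemma}\label{lm:interp}
There are $r,B$ depending only on $\delta$ with the following property. Given $w\colon\K\to\K$, one can find in time $q^{O_\delta(1)}$ a nonzero $Q\in\K[X,Y_0,\dots,Y_r]$, of degree at most $Bq^2$ in $X$ and total degree at most $B$ in the $Y_j$, such that $Q[u]=0$ whenever $\deg u\leq dq$ and $u$ agrees with $w$ on at least $(\rho+\delta)q^2$ points.
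\end{lemma}
\begin{proof}
Let $\theta=\delta/3$, $H=\sum_{j=1}^r1/j$ and $W=(1+\theta/2)(r+1)/H$. For a large integer $M$, put
\[
\Lambda(x)=\Bigl\{c\in\mathbb{Z}_{\geq0}^r:\sum_jjc_j\leq x\Bigr\},\qquad
\Lambda'=\Bigl\{c\in\Lambda(WM):\sum_jc_j\leq(1+\theta)M\Bigr\}.
\]
We look for $Q$ in the span of the monomials $X^aY_0^bY_1^{c_1}\cdots Y_r^{c_r}$ with $a<\theta Mq^2$, $b<\theta M$ and $c\in\Lambda'$. For each $\alpha\in\K$ we require, in formal variables $Z,E,Y_1,\dots,Y_r$, that
\begin{equation}\label{eq:local}
Q\Bigl(\alpha+Z,\;w(\alpha)-\sum_{j=1}^r(-Z)^jY_j+Z^{r+1}E,\;Y_1,\dots,Y_r\Bigr)\equiv0\pmod{Z^M}.
\end{equation}
With $Z=X-\alpha$ we have $u(\alpha)=\sum_j(-Z)^ju^{[j]}(X)$. So if $u(\alpha)=w(\alpha)$, then~\eqref{eq:local} shows that $Q[u]$ vanishes to order $M$ at $\alpha$. Also
\[
\deg Q[u]<\theta Mq^2+(1+2\theta)M\rho q^2\leq(\rho+\delta)Mq^2 .
\]
Hence $Q[u]=0$ for every $u$ as in the statement. The degree bounds hold with $B=2M$.

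It remains to show that the linear system~\eqref{eq:local} has a nonzero solution. It has at least $\theta^2M^2q^2|\Lambda'|$ unknowns. A monomial $Z^aE^bY^c$ on the left of~\eqref{eq:local} satisfies $(r+1)b\leq a$ and $\sum_jjc_j\leq WM+a$. So the number of equations is at most $q^2M\bigl(\frac{M}{r+1}+1\bigr)|\Lambda((W+1)M)|$.

As $M\to\infty$, these lattice point counts are asymptotic to volumes. A uniform point of the simplex $\{c\geq0:\sum_jjc_j\leq W\}$ has $\E\sum_jc_j=WH/(r+1)=1+\theta/2$. By Markov's inequality, $|\Lambda'|\geq(\theta/4-o(1))|\Lambda(WM)|$. Moreover,
\[
\frac{|\Lambda((W+1)M)|}{|\Lambda(WM)|}\to\Bigl(1+\frac1W\Bigr)^r\leq\exp\Bigl(\frac{H}{1+\theta/2}\Bigr)\leq(3r)^{1/(1+\theta/2)}.
\]
The ratio of unknowns to equations is thus at least $(1-o(1))\frac{\theta^3}{4}(r+1)(3r)^{-1/(1+\theta/2)}$. This exceeds $1$ if we choose $r$, and then $M$, large enough in terms of $\delta$.
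\end{proof}

We solve the equation by power series, following Kopparty~\cite{Kop}. Let $Q_0=Q$. As long as $Q_i$ involves some $Y_j$, let $Q_{i+1}$ be its partial derivative with respect to the one of largest index. Since $B<q$, all the $Q_i$ are nonzero, and within $B$ steps we reach a polynomial in $X$ alone. If $Q[u]=0$ and $\deg u\leq dq$, define the \emph{type} of $u$ to be the least $i$ with $Q_{i+1}[u]\neq0$. Then $Q_i[u]=0$, and $S_u=Q_{i+1}[u]$ is a nonzero polynomial of degree at most $2Bq^2$.

\begin{lemma}\label{lm:recursion}
Let $u$ have type $i$, let $z\in\F_{q^4}$ satisfy $S_u(z)\neq0$, and write $u(z+Z)=\sum_Nu_NZ^N$. If $(N\bmod q)>r$, then $u_N$ can be computed in polynomial time from $Q,i,z$ and $u_0,\dots,u_{N-1}$.
\end{lemma}
\begin{proof}
Let $Y_j$ be the variable of largest index in $Q_i$. Put $Z=X-z$ and $v=\sum_{l<N}u_lZ^l$. Then $(u-v)^{[l]}$ is divisible by $Z^{N-l}$ for $l\leq r$, and $N>r\geq j$. Expanding $Q_i$ to first order gives
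\[
0=Q_i[u]\equiv Q_i[v]+S_u(z)\binom Nju_NZ^{N-j}\pmod{Z^{N-j+1}}.
\]
The value $S_u(z)=Q_{i+1}[v](z)$ is known and nonzero. By Lucas's theorem, $\binom Nj$ is nonzero in $\F$, because $j\leq(N\bmod q)$. So we can solve for $u_N$.
\end{proof}

The next proof views a Reed--Muller code inside a Reed--Solomon code over an extension field, as in~\cite{PW}.

\begin{lemma}\label{lm:plane}
If $U$ is a plane, then $\Li_\delta(U)$ has size $q^{O_\delta(1)}$ and can be computed in time $q^{O_\delta(1)}$.
\end{lemma}
\begin{proof}
Identify $U$ with $\K$. Both coordinate functions are $\K$-linear combinations of $x$ and $x^q$. So each $P\in\Li_\delta(U)$ can be written as $P(x)=\bar P(x,x^q)$, with $\bar P\in\K[X_0,X_1]$ of degree at most $d$. Let
\[
u(X)=\bar P(X,X^q),\qquad v(X)=\bar P(X^q,X).
\]
These have degree at most $dq$, and on $\K$ we have $u(x)=P(x)$ and $v(x)=P(x^q)$. Apply Lemma~\ref{lm:interp} to $f(x)$ and to $f(x^q)$. This gives an equation for $u$ and an equation for $v$, neither depending on $P$. Since $4Bq^2<q^4$, some $z\in\F_{q^4}$ has $S_u(z^q)\neq0$ and $S_v(z)\neq0$.

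Let $p_{a,b}$ and $p'_{a,b}$, for $0\leq a,b<q$, be the Taylor coefficients of $\bar P$ at $(z^q,z)$ and at $(z^q,z^{q^2})$ respectively. Then
\[
v(z+Z)=\sum_{a,b}p_{a,b}Z^{qa+b},\qquad u(z^q+Z)=\sum_{a,b}p'_{a,b}Z^{a+qb}.
\]
Suppose we are given $z$, the types of $u$ and $v$, and the $p_{a,b}$ with $a,b\leq r$. Applying Lemma~\ref{lm:recursion} to $v$, in increasing order of $qa+b$, we compute all $p_{a,b}$ with $a\leq r$. These determine $\bar P$ modulo $(X_0-z^q)^{r+1}$. The two base points have the same first coordinate, so we now know all $p'_{a,b}$ with $a\leq r$. Applying Lemma~\ref{lm:recursion} to $u$, in increasing order of $a+qb$, we compute the remaining $p'_{a,b}$, and hence $P$.

There are at most $B^2q^{4+4(r+1)^2}$ choices for the given data. We can try each one and check the result.
\end{proof}

To pass to higher dimensions we fix restrictions to a few hyperplanes, much as in the decoding of tensor codes~\cite{GGR}.

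\begin{lemma}\label{lm:const}
For every $t$ and $\delta$ there is an integer $C$ such that, on each flat $U$ of dimension at most $t$, the list $\Li_\delta(U)$ has size at most $q^C$ and can be computed in time $q^C$.
\end{lemma}
\begin{proof}
For $t\leq2$ use Lemma~\ref{lm:plane}, adding dummy variables if needed. Let $t\geq2$, let $C$ be the constant for $t$ and $\delta/2$, and let $\dim U=t+1$. Choose $j=2C+4$ independent uniform hyperplanes $A_1,\dots,A_j$ of $U$. Independently, choose a uniform class of parallel hyperplanes $B_1,\dots,B_q$.

For each tuple $(\sigma_i)\in\prod_i\Li_{\delta/2}(A_i)$, look in each $\Li_{\delta/2}(B_b)$ for the members that agree with $\sigma_i$ on $A_i\cap B_b$ for all $i$. If there is exactly one for every $b$, output the function that they form together. This produces at most $q^{Cj}$ outputs.

Fix $P\in\Li_\delta(U)$. By Lemma~\ref{lm:sample}, all $j+q$ restrictions of $P$ lie in the corresponding lists, except with probability $(j+q)\delta^{-2}q^{-t}$. Now fix $B_b$ and $h\in\Li_{\delta/2}(B_b)$ with $h\neq P|_{B_b}$. The hyperplane $A_i$ is parallel to $B_b$ with probability at most $q^{-t}$, and otherwise meets it in a uniform $(t-1)$-flat. So $h=P$ on $A_i\cap B_b$ with probability at most $q^{-t}+\delta^{-1}q^{1-t}\leq q^{-1/2}$, independently for each $i$. A union bound over $b$ and $h$ gives $q^{1+C-j/2}=1/q$.

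Thus $P$ is output with probability at least $1/2$, and $|\Li_\delta(U)|\leq2q^{Cj}$. To compute the list, try all choices of the hyperplanes and check the outputs.
\end{proof}

\subsection{Parameterizing the List}\label{sec:chart}
In this section we describe the members of the global list by polynomials of bounded degree. For a hyperplane $A$ of a flat, fix an affine function $\ell_A$ whose zero set is $A$. We first show that high order contact along a hyperplane is rare in any family of polynomial size.

\begin{lemma}\label{lm:contact}
Let $U$ be a $10$-flat, let $C$ be a fixed positive integer, and let $\Hs\subseteq\Po(U)$ have size at most $q^C$. Put $m=2C+2$. Then $\Hs$ can be ordered so that for each $h\in\Hs$, at most a $q^{-7}$ fraction of the hyperplanes $A\subseteq U$ satisfy $\ell_A^m\mid h-h'$ for some $h'$ preceding $h$.
\end{lemma}
\begin{proof}
Let $\Hs'\subseteq\Hs$ be nonempty. Call $A$ \emph{bad} for $h\in\Hs'$ if another member of $\Hs'$ is congruent to $h$ modulo $\ell_A^m$. It suffices to find a member of $\Hs'$ for which at most a $q^{-7}$ fraction of the hyperplanes are bad, since we can put it last, remove it and repeat. Suppose there is none. As $U$ has at least $q^{10}$ hyperplanes, each member has at least $q^3$ bad ones.

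For each $A$, choose a matching inside the congruence classes modulo $\ell_A^m$ that covers at least half of the members for which $A$ is bad. Label its edges by $A$. We get at least $q^3|\Hs'|/4$ edges in total, and edges that share a vertex have different labels.

For an edge $\{h,h'\}$ with label $A$, write $h-h'=\ell_A^iR$, where $m\leq i\leq d$ and $R|_A\neq0$. Then $R(x)\neq0$ for at least $\delta q^9$ points $x\in A$. There are at most $q^{11}$ pairs $(x,i)$, so one pair arises in this way from at least $\delta q|\Hs'|/4$ edges. Keep only those edges, and take $x$ as the origin. Along a remaining edge with label $A$,
\[
h-h'=c\,\ell_A^i+(\text{terms of degree greater than }i),\qquad c\neq0,
\]
and $\ell_A$ is a linear form. Pass to a nonempty subgraph of minimum degree at least $\delta q/4$, and fix a vertex in it. With $N=C+1$, at least $(\delta q/4-N)^N$ walks of length $N$ start at this vertex and have distinct labels.

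For distinct hyperplanes $A_1,\dots,A_s$ through $x$ with $s\leq2N$, the powers $\ell_{A_j}^i$ are linearly independent. To see this, choose for each $j\geq2$ a direction on which $\ell_{A_j}$ vanishes and $\ell_{A_1}$ does not. Differentiating once in each of these directions kills every power except $\ell_{A_1}^i$, which survives because $s\leq i<q$. The same applies to each of the other indices.

The degree $i$ part of the difference between the two ends of a walk is $\sum_jc_j\ell_{A_j}^i$, where the $A_j$ are its labels and all $c_j\neq0$. So the endpoint determines the set of labels. The sequence of labels determines the walk, and hence $|\Hs'|\geq(\delta q/4-N)^N/N!>q^C$, a contradiction.
\end{proof}

\begin{definition}
A \emph{chart} with degrees $(e_1,\dots,e_s)$ for a nonempty family $\Fam\subseteq\Po(\F^n)$ consists of a function $\Phi\colon\F^n\times\F^s\to\F$ and, for each $P\in\Fam$, a tuple $\xi^P=(\xi_1^P,\dots,\xi_s^P)$ of polynomials on $\F^n$ with $\deg\xi_i^P\leq e_i$. We require that every $P\in\Fam$ satisfies
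\[
\Pr_{y\in\F^n}\bigl[P(y)\neq\Phi(y,\xi^P(y))\bigr]\leq q^{-5}.
\]
\end{definition}
The function $\Phi$ is arbitrary, and $s=0$ is allowed.

\begin{lemma}\label{lm:chart}
Suppose $n\geq16$ and $\Li_\delta(\F^n)$ is nonempty. Then some subfamily containing at least half of $\Li_\delta(\F^n)$ has a chart whose tuple of degrees depends only on $\delta$.
\end{lemma}
\begin{proof}
Let $C$ be the constant of Lemma~\ref{lm:const} for dimension $10$ and $\delta/2$, and let $m=2C+2$. For each $10$-flat $U$, order $\Li_{\delta/2}(U)$ as in Lemma~\ref{lm:contact}. Choose a uniform $9$-flat $A$, a point $a_0\in A$, and $C+7$ independent uniform linear functionals $\varphi_i$ on $\Po(A)$.

For $y\notin A$, the map $(a,\lambda)\mapsto a+\lambda(y-a_0)$ identifies $A\times\F$ with $A_y$. For $h\in\Po(A_y)$, write
\[
h\bigl(a+\lambda(y-a_0)\bigr)=\sum_jh_{j,y}(a)\lambda^j,\qquad\xi^h(y)=\bigl(\varphi_i(h_{j,y})\bigr)_{i\leq C+7,\;0\leq j<m},
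\]
where $h_{j,y}\in\Po(A)$. For a global polynomial $P$ the same formulas make sense for all $y$, and $\varphi_i(P_{j,y})$ is a polynomial of degree at most $j$ in $y$. This defines $\xi^P$. Let $\Phi(y,v)=h(y)$, where $h$ is the first member of $\Li_{\delta/2}(A_y)$ with $\xi^h(y)=v$. If $y\in A$ or there is no such member, let $\Phi(y,v)=0$.

Fix $P\in\Li_\delta(\F^n)$ and take $y$ uniform. Given $y\notin A$, the flat $U=A_y$ is uniform and $A$ is a uniform hyperplane of it. We have $\Phi(y,\xi^P(y))=P(y)$ unless one of the following happens:
\begin{enumerate}
\item $y\in A$;
\item $P|_U\notin\Li_{\delta/2}(U)$;
\item $P|_U$ is in this list, and an earlier member is congruent to it modulo $\ell_A^m$;
\item some member $h$ of this list is not congruent to $P|_U$ modulo $\ell_A^m$, yet $\xi^h(y)=\xi^P(y)$.
\end{enumerate}
The first three events have probability at most $q^{-7}$ each, by $n\geq16$, Lemma~\ref{lm:sample} and Lemma~\ref{lm:contact} respectively. In the fourth, $h_{j,y}\neq P_{j,y}$ for some $j<m$, so each $h$ contributes at most $q^{-C-7}$ over the choice of the functionals. The total is at most $4q^{-7}$.

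By Markov's inequality, the error over $y$ exceeds $q^{-5}$ with probability at most $4q^{-2}\leq1/2$. So some choice of $A$, $a_0$ and the functionals works for at least half of the list.
\end{proof}

\subsection{Pruning the List}\label{sec:prune}
The goal of this section is item 1 of Theorem~\ref{th:list}. We pass to heavy subfamilies until the chart is pseudorandom, and then show that only one polynomial is left.

\begin{definition}
For a chart with degrees $(e_1,\dots,e_s)$, let $N=\sum_i(e_i+1)$ and $K=2^{\max_ie_i}(N+10)$. The chart is \emph{regular} if all $e_i\geq1$ and, for every $e$ and every nonzero $c\in\F^s$ supported on $\{i:e_i=e\}$,
\[
\E_{P,P'\in\Fam}\Bigl[\bias_e\Bigl(\sum_ic_i(\xi_i^P-\xi_i^{P'})\Bigr)\Bigr]\leq q^{-K}.
\]
Here $P,P'$ are independent and uniform. A chart with $s=0$ is regular.
\end{definition}

\begin{lemma}\label{lm:regularize}
If $\Fam$ has a chart with degrees $(e_1,\dots,e_s)$, all less than $q$, then some $\Fam'\subseteq\Fam$ with $|\Fam'|\geq q^{-\kappa}|\Fam|$ has a regular chart. Here $\kappa$ depends only on $(e_1,\dots,e_s)$.
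\end{lemma}
\begin{proof}
Suppose the chart is not regular. If some $e_i=0$, partition $\Fam$ by the constant $\xi_i^P$, keep the largest part, and substitute this constant into $\Phi$. This removes a coordinate and loses a factor of at most $q$.

Otherwise, regularity fails for some $e$ and $c$. By averaging, there is a fixed $P'$ such that for at least a $q^{-K-1}$ fraction of $P\in\Fam$, the polynomial $g^P=\sum_ic_i(\xi_i^P-\xi_i^{P'})$ has $\bias_e(g^P)\geq q^{-K-1}$. Keep only these $P$. By~\eqref{eq:rank}, each $g^P$ is the same fixed function of $2R+1$ polynomials of degree at most $e-1$, where $R$ depends only on $e$ and $K$.

Choose $i$ with $c_i\neq0$, and replace $\xi_i^P$ by these $2R+1$ polynomials. Since $P'$ is fixed, $\xi_i^P(y)$ can be recovered from $y$ and the new coordinates by a rule that does not depend on $P$. Composing $\Phi$ with this rule gives a chart with the same error.

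In both cases, the vector that counts the coordinates of each degree decreases in lexicographic order, with the highest degree compared first. This order is well founded. Each vector has only finitely many possible successors, and the exponent lost in a step is bounded in terms of the vector alone. The lemma follows by induction.
\end{proof}

Let $\Xi$ be the space of $s$-tuples of univariate polynomials whose $i$th entry has degree at most $e_i$, so that $|\Xi|=q^N$. For $y,z\in\F^n$, let $\xi^P_{y,z}\in\Xi$ be the tuple $\lambda\mapsto\xi^P(y+\lambda z)$.

\begin{lemma}\label{lm:equi}
For a regular chart and independent uniform $P\in\Fam$ and $y,z\in\F^n$, the triple $(y,z,\xi^P_{y,z})$ is within statistical distance $q^{-5}$ of the uniform distribution on $\F^n\times\F^n\times\Xi$.
\end{lemma}
\begin{proof}
Assume $s\geq1$. We bound the collision probability. Let $\Delta_i=\xi_i^P-\xi_i^{P'}$, and write $\Delta_i(y+\lambda z)=\sum_{j=0}^{e_i}\Delta_{i,j}(y,z)\lambda^j$. For $c=(c_{i,j})\in\F^N$ let $g_c=\sum_{i,j}c_{i,j}\Delta_{i,j}$. Then
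\[
\Pr_{P,P',y,z}\bigl[\xi^P_{y,z}=\xi^{P'}_{y,z}\bigr]=q^{-N}\sum_c\E_{P,P'}\E_{y,z}\omega^{g_c(y,z)}.
\]
Fix $c\neq0$. Among the pairs with $c_{i,j}\neq0$, take one with $e_i$ largest. Call this degree $e$, and fix the corresponding $j$. The polynomial $g_c$ has degree at most $e$. Its part of degree $e-j$ in $y$ and degree $j$ in $z$ is
\[
\frac{1}{(e-j)!\,j!}\sum_{i:e_i=e}c_{i,j}\tilde\Delta_i(y,\dots,y,z,\dots,z).
\]
Take $e-j$ differences in $y$ and $j$ differences in $z$, in directions $h_1,\dots,h_e$. This kills every other part and leaves $\sum_{i:e_i=e}c_{i,j}\tilde\Delta_i(h_1,\dots,h_e)$. So $e$ applications of Cauchy--Schwarz give
\[
\Bigl|\E_{y,z}\omega^{g_c(y,z)}\Bigr|^{2^e}\leq\bias_e\Bigl(\sum_{i:e_i=e}c_{i,j}\Delta_i\Bigr).
\]
By regularity and Jensen's inequality, $\E_{P,P'}|\E_{y,z}\omega^{g_c}|\leq q^{-K/2^e}\leq q^{-N-10}$. The collision probability is therefore at most $q^{-N}(1+q^{-10})$.

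A distribution on $\Xi$ with collision probability $p$ is within distance $\sqrt{q^Np-1}$ of uniform. Apply this for each $(y,z)$, and average using Jensen's inequality.
\end{proof}

\begin{lemma}\label{lm:single}
If $n\geq16$ and $\Fam\subseteq\Li_\delta(\F^n)$ has a regular chart, then $|\Fam|=1$.
\end{lemma}
\begin{proof}
Call $(y,z,\xi)\in\F^n\times\F^n\times\Xi$ \emph{good} if $\lambda\mapsto\Phi(y+\lambda z,\xi(\lambda))$ is a polynomial of degree at most $d$. By a union bound over $\lambda$, for $\xi=\xi^P_{y,z}$ this map equals $\lambda\mapsto P(y+\lambda z)$ except with probability $q^{-4}$. By Lemma~\ref{lm:equi}, a uniform triple is good except with probability $2q^{-4}$.

Let $\zeta=(\zeta_1,\dots,\zeta_s)$ be a uniformly random tuple of polynomials on $\F^n$ with $\deg\zeta_i\leq e_i$, and define
\[
G(y,v)=\Phi(y,\zeta(y)+v).
\]
On the line $(y,\alpha)+\lambda(z,\beta)$, the function $G$ equals $\Phi(y+\lambda z,\xi(\lambda))$ with $\xi(\lambda)=\zeta(y+\lambda z)+\alpha+\lambda\beta$. If $z\neq0$, the restriction of $\zeta$ to the line is uniform in $\Xi$. All $e_i\geq1$, so $\alpha+\lambda\beta$ lies in $\Xi$, and $\xi$ is uniform too. Thus for some fixed $\zeta$, the function $G$ fails to have degree at most $d$ on a random line with probability at most $2q^{-4}+q^{-n}\leq q^{-3}$. By Theorem~\ref{th:RS}, $G$ is $2q^{-3}$-close to some $F\in\Po(\F^n\times\F^s)$.

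Evaluating at $\lambda=0$ in Lemma~\ref{lm:equi}, the pair $(y,\xi^P(y)-\zeta(y))$ is within distance $q^{-5}$ of uniform. Therefore
\begin{equation}\label{eq:PF}
\Pr_{P,y}\bigl[P(y)\neq F(y,\xi^P(y)-\zeta(y))\bigr]\leq2q^{-3}+2q^{-5}\leq3q^{-3}.
\end{equation}
Every $P\in\Fam$ has agreement at least $\rho+\delta$ with $f$. Using the near uniformity again,
\[
\Pr_{y,v}[F(y,v)=f(y)]\geq\rho+\delta-4q^{-3}>\rho .
\]
By Lemma~\ref{lm:SZ}, $F$ does not depend on $v$. If $|\Fam|\geq2$, then at least half of the members of $\Fam$ differ from $F$, each on at least a $\delta$ fraction of the points. This contradicts~\eqref{eq:PF}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:list}, item 1]
For $n<16$ use Lemma~\ref{lm:const}. For $n\geq16$ and a nonempty list, Lemmas~\ref{lm:chart} and~\ref{lm:regularize} give a subfamily of size at least $\frac12q^{-\kappa}|\Li_\delta(\F^n)|$ with a regular chart, where $\kappa$ depends only on $\delta$. By Lemma~\ref{lm:single}, $|\Li_\delta(\F^n)|\leq2q^\kappa$.
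\end{proof}

\subsection{From a Pinned Flat to a Global Polynomial}\label{sec:pin}
We now carry out the conditioning argument of~\cite{IKW,BDN,MZ} with a pinned flat. By what we just proved, there is a positive integer $C=C(\delta)$ such that $|\Li_{\delta/2}(U)|\leq q^C$ for flats $U$ of every dimension. Set $t=2C+7$.

\begin{definition}
For a $t$-flat $A$ and $\sigma\in\Po(A)$, define $f_{A,\sigma}\colon\F^n\to\F$ as follows. On $A$ it equals $\sigma$. For $y\notin A$, if exactly one $h\in\Li_{\delta/2}(A_y)$ restricts to $\sigma$, then $f_{A,\sigma}(y)=h(y)$; otherwise $f_{A,\sigma}(y)=0$.

For a flat $V\supseteq A$ and $h\in\Po(V)$, we say that $A$ \emph{pins} $h$ if $\sigma=h|_A$ lies in $\Li_{\delta/2}(A)$ and $f_{A,\sigma}|_V$ is $q^{-5}$-close to $h$.
\end{definition}

\begin{lemma}\label{lm:pin}
If $\dim V>t$ and $h\in\Li_\delta(V)$, then a uniform $t$-flat $A\subseteq V$ pins $h$ with probability at least $1-q^{-C-1}$.
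\end{lemma}
\begin{proof}
Choose $y\in V\setminus A$ uniformly. Then $U=A_y$ is a uniform $(t+1)$-flat in $V$, and $A$ is a uniform hyperplane of $U$. We have $f_{A,h|_A}(y)=h(y)$ unless $h|_U\notin\Li_{\delta/2}(U)$, or another member of this list agrees with $h$ on $A$. By Lemma~\ref{lm:sample}, this has probability at most
\[
\delta^{-2}q^{-t-1}+\delta^{-1}q^{C-t}\leq2\delta^{-1}q^{C-t}.
\]
By Markov's inequality, the error over $y$ exceeds $q^{-5}$ for at most a $2\delta^{-1}q^{C+5-t}$ fraction of the flats $A$. Also, $h|_A\notin\Li_{\delta/2}(A)$ with probability at most $\delta^{-2}q^{-t}$. The sum is at most $q^{C+6-t}=q^{-C-1}$.
\end{proof}

\begin{lemma}\label{lm:global}
Let $k\geq t+C+16$, let $A$ be a $t$-flat, and let $\C$ contain at least a $q^{-C-2}$ fraction of the $k$-flats through $A$. Suppose each $V\in\C$ has a polynomial $T(V)\in\Po(V)$ that is pinned by $A$, has agreement at least $\eps$ with $f$, and restricts to the same $\sigma$ on $A$. Then there is $g\in\Po(\F^n)$ with $\agr(g,f)\geq\eps-1/q$ such that $g|_V=T(V)$ for some $V\in\C$.
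\end{lemma}
\begin{proof}
The error in Lemma~\ref{lm:link} is at most $\sqrt{6q^{-11}}\leq q^{-5}$. For $V\in\C$ and uniform $y,y'\in V$, each point $y+\lambda(y'-y)$ is uniform in $V$. So $f_{A,\sigma}$ equals $T(V)$ on all of these points, except with probability $q^{-4}$. By Lemma~\ref{lm:link}, $f_{A,\sigma}$ has degree at most $d$ on a random line of $\F^n$, except with probability $2q^{-4}$. Theorem~\ref{th:RS} gives $g\in\Po(\F^n)$ that is $4q^{-4}$-close to $f_{A,\sigma}$.

Applying Lemma~\ref{lm:link} to the event $g(y)\neq f_{A,\sigma}(y)$, we get
\[
\Pr_{V\in\C,\;y\in V}[g(y)\neq T(V)(y)]\leq4q^{-4}+2q^{-5}\leq5q^{-4}.
\]
This is less than $\delta$, so $g|_V=T(V)$ for some $V\in\C$. Applying Lemma~\ref{lm:link} to the event $g(y)=f(y)$ gives $\agr(g,f)\geq\eps-5q^{-4}-q^{-5}\geq\eps-1/q$.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:main} and~\ref{th:list}}
We keep the constants $C$ and $t$ of Section~\ref{sec:pin}.

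\begin{proof}[Proof of Theorem~\ref{th:main}]
For item 1, let $k\geq t+C+16$, and suppose that the conclusion fails on a set $\mathcal B$ of at least a $1/q$ fraction of the $k$-flats. For each $V\in\mathcal B$, let $T(V)$ be a polynomial that witnesses the failure. In particular $T(V)\in\Li_\delta(V)$.

Choose a uniform $k$-flat $V$ and a uniform $t$-flat $A\subseteq V$. By Lemma~\ref{lm:pin}, with probability at least $1/(2q)$ we have that $V\in\mathcal B$ and $A$ pins $T(V)$. Fix an $A$ for which this holds for at least a $1/(2q)$ fraction of the $k$-flats through it. Partition those flats according to $T(V)|_A\in\Li_{\delta/2}(A)$. There are at most $q^C$ parts, so one of them satisfies the hypothesis of Lemma~\ref{lm:global}. The resulting $g$ has agreement at least $\eps-1/q$ with $f$ and extends $T(V)$ for some $V\in\mathcal B$. This contradicts the choice of $T(V)$.

For item 2, we have $\E_V[\agr(T(V),f)]=\eps$. Hence at least a $1/q$ fraction of the flats satisfy $\agr(T(V),f)\geq\eps-1/q\geq\rho+\delta/2$. Take $k_0,q_0$ large enough that item 1 also holds with $\delta/2$ in place of $\delta$. Then one of these entries extends to a global polynomial with agreement at least $\eps-2/q$.
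\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:list}, item 2]
If $n\leq t$, compute the whole list by Lemma~\ref{lm:const}. Otherwise choose a uniform $t$-flat $A$, compute $\Li_{\delta/2}(A)$, and output one program for each $\sigma$ in it. On input $y$, the program picks a uniform $z\in\F^n$ and evaluates $f_{A,\sigma}(y+\lambda z)$ for $\lambda=1,\dots,d+1$. It outputs the value at $\lambda=0$ of the interpolating polynomial of degree at most $d$. Each evaluation requires at most one list on a $(t+1)$-flat, so it takes time $q^{O_\delta(1)}\poly(n)$ by Lemma~\ref{lm:const}.

By Lemma~\ref{lm:pin} with $V=\F^n$ and a union bound, with probability at least $1-1/q$ the flat $A$ pins every $g\in\Li_\delta(\F^n)$. In that case there is a program for $\sigma=g|_A$. Each of its $d+1$ evaluation points is uniform, so on every input $y$ it outputs $g(y)$ with probability at least $1-q^{-4}$. Enlarging the constant in the statement to cover the running time completes the proof.
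\end{proof}

\end{document}
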